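\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbf X}
\newcommand{\W}{\mathbf W}
\newcommand{\Y}{\mathbf Y}
\newcommand{\B}{\mathbf B}
\newcommand{\G}{\mathbf G}
\newcommand{\RR}{\mathbf R}
\newcommand{\uu}{\mathbf u}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Pb}{\mathbb P}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Eigenvectors of L\'evy matrices]{On the Exact Order of Eigenvector Delocalization for L\'evy Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random matrices, heavy tails, delocalization, resolvent, moment matching}

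\begin{abstract}
Let $\X$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent copies of a symmetric random variable with tail $x^{-\alpha}$, $0<\alpha<2$. We find the order of the largest coordinate of the eigenvectors of the L\'evy matrix $n^{-1/\alpha}\X$. On every compact interval of the delocalized phase, with high probability all unit eigenvectors have sup-norm at most $Cn^{-1/2}\log^{1/\alpha}n$, and all but a vanishing fraction of them have sup-norm at least $cn^{-1/2}\log^{1/\alpha}n$. The delocalized phase is the real line if $\alpha\ge1$ and contains a neighbourhood of the origin if $\alpha<1$. This replaces the factor $n^\epsilon$ in the bound of Aggarwal, Lopatto and Yau by the correct power of the logarithm. It also shows that the order $n^{-1/2}\log^{1/2}n$ of Wigner matrices fails for every $\alpha<2$. The proof adapts the descent and moment matching scheme of G\"otze, Naumov, Tikhomirov and Timushev.
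\end{abstract}

\maketitle

\section{Introduction and main result}

Let $\X=[X_{jk}]_{j,k=1}^n$ be a real symmetric random matrix with i.i.d.\ entries $X_{jk}$, $j\le k$. We study the case of infinite variance, described by the following conditions $\mathbf{(C0)}$:
\begin{itemize}
\item $X_{11}$ and $-X_{11}$ have the same law;
\item $\Pb(|X_{11}|>x)=x^{-\alpha}(1+O(x^{-\delta}))$ as $x\to\infty$, for some $0<\alpha<2$ and $\delta>0$.
\end{itemize}
Suitably normalized symmetric stable, Pareto and Student laws are examples. The matrix $\W:=n^{-1/\alpha}\X$ is called a {\it L\'evy matrix}. Let $\lambda_1\le\dots\le\lambda_n$ be its eigenvalues and $\uu_1,\dots,\uu_n$ corresponding orthonormal eigenvectors. The norm $\|\uu_k\|_\infty=\max_j|\uu_k(j)|$ lies between $n^{-1/2}$ and $1$ and is the standard measure of delocalization. It is related to the resolvent $\RR(z):=(\W-z\mathbf I)^{-1}$, $z=u+iv$, by
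\begin{equation}\label{eq:vec}
|\uu_k(j)|^2\le v\im\RR_{jj}(\lambda_k+iv),\qquad v>0 .
\end{equation}

For matrices with light tails this norm is well understood. Erd\H os, Schlein and Yau~\cite{ESY} bounded it by $n^{-1/2}$ times a power of $\log n$. The optimal bound
\begin{equation}\label{eq:wigner}
\|\uu_k\|_\infty\le Cn^{-1/2}\log^{1/2}n
\end{equation}
was obtained in the bulk by Vu and Wang~\cite{VW}, and for all eigenvectors, under eight moments, by G\"otze, Naumov, Tikhomirov and Timushev~\cite{GNTT}. For sharp constants and Gumbel fluctuations see~\cite{BL},~\cite{Os}, and for sparse graphs see~\cite{HK}.

For L\'evy matrices, the physics papers~\cite{CB},~\cite{TBT} led to the following picture. If $\alpha\ge1$, eigenvectors are delocalized at all finite energies. If $\alpha<1$, they are delocalized only up to a mobility edge. The limiting spectral distribution was found in~\cite{BAG}, and the first delocalization bounds are due to Bordenave and Guionnet~\cite{BG1},~\cite{BG2}. The best bound in the literature is that of Aggarwal, Lopatto and Yau~\cite{ALY}: with high probability
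\begin{equation}\label{eq:ALY}
\|\uu_k\|_\infty\le n^{-1/2+\epsilon}\quad\text{for every fixed }\epsilon>0 .
\end{equation}
They proved it on compact sets of non-zero energies for $1<\alpha<2$, and at small energies for $\alpha$ outside a countable set. Aggarwal, Lopatto and Marcinek~\cite{ALM} showed that at small energies a single coordinate $\sqrt n\,\uu_k(j)$ has a non-Gaussian limit law. The mobility edge was studied in~\cite{ABL}.

These results leave open the true size of $\|\uu_k\|_\infty$, and in particular whether~\eqref{eq:wigner} holds. We show that it does not, and that the correct exponent of the logarithm is $1/\alpha$.

\subsection{Main result}
Put $\beta:=\alpha/2$. Let $\{\xi_l\}$ be a Poisson process on $(0,\infty)$ with intensity $\Pi$, where $\Pi(s,\infty)=s^{-\beta}$. Let $\C^+$ be the open upper half-plane. For $z\in\overline{\C^+}$ and a probability measure $\nu$ on $\overline{\C^+}$ with finite first moment, denote by $T_z\nu$ the law on the Riemann sphere of
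$$
-\frac1{z+S},\qquad S:=\sum_l\xi_lr_l,
$$
where the $r_l$ are i.i.d.\ with law $\nu$ and independent of $\{\xi_l\}$. A {\it solution at $z$} is such a measure with $T_z\nu=\nu$ and $\nu(\C^+)=1$. For $v>0$ there is exactly one solution $\nu_z$, and it is the limit law of $\RR_{jj}(z)$, see~\cite{BCC}. Following the usual criterion (cf.~\cite{BG1},~\cite{ABL}), we define the {\it delocalized phase} by
$$
\D:=\Big\{u\in\R:\ \limsup_{v\downarrow0}y(\nu_{u+iv})>0\Big\},\qquad y(\nu):=\int(\im r)^\beta\,d\nu(r).
$$
Let $d_1$ be the Wasserstein distance of order one.

\begin{proposition}\label{prop:D}
$(i)$ There is at most one solution at each $z\in\overline{\C^+}$, and there is one at each $z\in\C^+$.\\
$(ii)$ The set $\D$ is open, a solution $\nu_u$ exists at each $u\in\D$, and $z\mapsto\nu_z$ is $d_1$-continuous on $\C^+\cup\D$.\\
$(iii)$ We have $0\in\D$ for every $\alpha$, and $\D=\R$ if $\alpha\ge1$.
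\end{proposition}

The function $\rho(u):=\pi^{-1}\int\im r\,d\nu_u(r)$ is thus positive and continuous on $\D$. We shall see that the number of eigenvalues in a compact interval $J\subset\D$ is $n\int_J\rho+o(n)$. Our main result is the following.

\begin{theorem}\label{th:main}
Assume $\mathbf{(C0)}$ and let $J\subset\D$ be a compact interval of positive length.\\
$(i)$ For every $D>0$ there is $C>0$ such that for all large $n$
$$
\Pb\Big(\max_{k:\,\lambda_k\in J}\|\uu_k\|_\infty\ge\frac{C\log^{1/\alpha}n}{\sqrt n}\Big)\le n^{-D}.
$$
$(ii)$ There is $c>0$ such that
$$
\lim_{n\to\infty}\frac1n\E\Big|\Big\{k:\ \lambda_k\in J,\ \|\uu_k\|_\infty<\frac{c\log^{1/\alpha}n}{\sqrt n}\Big\}\Big|=0 .
$$
\end{theorem}

In particular, $\max_{\lambda_k\in J}\|\uu_k\|_\infty$ is of exact order $n^{-1/2}\log^{1/\alpha}n$ with probability tending to one. We do not identify the best constants, and we do not exclude $o(n)$ exceptional eigenvectors in $(ii)$. Part $(i)$ follows from~\eqref{eq:vec} and the next bound, in which $m_n(z):=n^{-1}\Tr\RR(z)$.

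\begin{theorem}\label{th:res}
Under the same assumptions, for every $D>0$ there is $C>0$ such that for large $n$, with probability at least $1-n^{-D}$,
\begin{equation}\label{eq:res}
\im m_n(z)\le C,\qquad \max_j\im\RR_{jj}(z)\le C\log^{2/\alpha-1}n
\end{equation}
for all $u\in J$ and $n^{-1}\log n\le v\le1$.
\end{theorem}

\subsection{Sketch of the proof}
The exponent comes from two effects. First, a row of $\W$ has no entry larger than $x$ with probability about $\exp(-x^{-\alpha})$. Hence there are many rows whose entries are at most of order $\log^{-1/\alpha}n$. Two such rows, joined by one entry close to $|u|$, form a resonance at the energy $u$, and $\im\RR_{jj}$ is then of order $\log^{2/\alpha-1}n$. Second, $\sqrt n\,\uu_k(j)$ behaves like a Gaussian variable with variance proportional to $\im\RR_{jj}$. Maximizing over the resonant rows adds one more factor $\log n$ to $n|\uu_k(j)|^2$.

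To make this rigorous we use the scheme by which~\eqref{eq:wigner} is proved in~\cite{GNTT}. There, a crude resolvent bound is carried to the optimal scale by the descent inequality $|\RR_{jj}(u+iv/s)|\le s|\RR_{jj}(u+iv)|$ of~\cite{CMS}. The loss is then removed by comparing moments of order $\log n$ with those of a more tractable ensemble with matching moments. The errors of this comparison are bounded by the moments themselves, so the crude bound does not enter the final constant.

Section~\ref{sec:local} gives the crude bound, at the scale $v=n^{-1+\varepsilon}$, by a Stein type estimate and a descent in $v$. No sub-Gaussian ensemble can match $\W$. In Section~\ref{sec:match} we therefore keep the large entries and match only the small ones, using a matrix $\Y$ with a small Gaussian component. The idea of trading small entries for a Gaussian component is due to~\cite{ALY}. Section~\ref{sec:gauss} proves both bounds for $\Y$. The upper bound uses the method of characteristics, as in~\cite{vSW}. The lower bound uses an entropy estimate, which shows that neighbouring eigenvectors of $\Y$ are nearly uniformly distributed in their span. Section~\ref{sec:limit} proves Proposition~\ref{prop:D}.

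\subsection{Notations}
We put
$$
L_n:=\log^{2/\alpha}n,\quad t:=\frac{\log n}{L_n},\quad \varepsilon:=\frac{\min(\alpha,2-\alpha)}{50},\quad v_1:=n^{-1+\varepsilon},\quad\tau:=n^{-1+4\varepsilon}.
$$
Note that $t\to0$. The letters $c,C$ denote positive constants that may depend on $J$ and on the law of $X_{11}$, and $n$ is always large. A statement holds {\it with overwhelming probability} (w.o.p.) if, for every $D>0$, it holds with probability at least $1-n^{-D}$, with constants that may also depend on $D$.

We fix a compact interval $J'\subset\D$ containing $J$ in its interior. Every statement proved for $J$ may also be applied to $J'$. Let $\mathbb D(J):=\{z:u\in J,\ v_1\le v\le1\}$.

The symbols $\RR,m_n,\lambda_k,\uu_k$ refer to the matrix under discussion. We set $\mu_z:=n^{-1}\sum_j\delta_{\RR_{jj}(z)}$ and $\mu(\phi):=\int\phi\,d\mu$. The resolvent of the matrix without its $j$-th row and column is $\RR^{(j)}$, extended by zeros. Finally, $\Xi:=\sum_l\xi_l$, and $\G$ is a GOE matrix with density proportional to $\exp(-\frac n4\Tr\G^2)$, independent of $\W$.

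\section{Proof of the main result}\label{sec:main}

We shall need several matrices besides $\W$. A real symmetric matrix satisfies the conditions $\mathbf{(C1)}$ if:
\begin{itemize}
\item its entries on and above the diagonal are independent and symmetric, with one law on the diagonal and one law above it;
\item each entry $h$ satisfies, with $\delta':=\min(\delta,1)/4$ and for all $s\ge n^{-1/2}$,
\begin{equation}\label{eq:C1}
n\Pb(h^2>s)=s^{-\beta}(1+O(n^{-\delta'})),\qquad n\E\min(h^2,s)\le Cs^{1-\beta}.
\end{equation}
\end{itemize}
All estimates under $\mathbf{(C1)}$ will depend on the matrix only through the constants in~\eqref{eq:C1}.

Let $\psi_{jk}$ be the indicator of $\{|W_{jk}|>n^{-1/2}\}$. By $\mathbf{(C0)}$,
\begin{equation}\label{eq:mom}
\E\psi_{jk}\le Cn^{-1+\beta},\quad \sigma^2:=\E[W_{jk}^2\,|\,\psi_{jk}=0]\asymp n^{-2+\beta},\quad \E[W_{jk}^4\,|\,\psi_{jk}=0]\le Cn^{-3+\beta}.
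\end{equation}
Since $4\varepsilon<\beta$, there is $\varkappa\in(0,1)$ with $\varkappa^2\sigma^2+\tau/n=\sigma^2$. Define
$$
B_{jk}:=\psi_{jk}W_{jk}+(1-\psi_{jk})\varkappa W_{jk},\qquad \Y:=\B+\sqrt\tau\,\G .
$$
The matrices $\W$ and $\B$ satisfy $\mathbf{(C1)}$. So does $\Y$. Indeed, $\tau\le n^{-1/2}$, and for $x\ge n^{-1/4}$ the Gaussian part of an entry exceeds $xn^{-1/4}$ in absolute value with probability at most $n^{-2}x^{-\alpha}$.

The proof rests on five lemmas, which are proved in Sections~\ref{sec:local}--\ref{sec:gauss}.

\begin{lemma}\label{lem:local}
Assume $\mathbf{(C1)}$. There is a sequence $\omega_n\to0$ such that w.o.p., for all $z\in\mathbb D(J)$ and all $j$,
$$
d_1(\mu_z,\nu_z)\le\omega_n,\qquad \im\RR_{jj}(z)\ge ct\,|\RR_{jj}(z)|^2 .
$$
\end{lemma}

It follows that w.o.p.
\begin{equation}\label{eq:apriori}
c\le\im m_n(z)\le C,\qquad\max_j|\RR_{jj}(z)|\le C/t,\qquad z\in\mathbb D(J).
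\end{equation}
Moreover, $\im m_n(u+iv_1)=\pi\rho(u)+o(1)$ uniformly on $J'$. Integrate this over $J$, and use~\eqref{eq:apriori} on $J'$ to bound the number of eigenvalues within $\sqrt{v_1}$ of the endpoints. We obtain that w.o.p.
\begin{equation}\label{eq:count}
|\{k:\lambda_k\in J\}|=n\int_J\rho+o(n).
\end{equation}

By an {\it observable} we mean a function of the matrix of the form
$$
Q=\frac{1+\im\Tr\mathbf D\RR(z)}{1+\im\Tr\mathbf D'\RR(z)},\qquad u\in J',\quad (n\log^2n)^{-1}\le v\le1,
$$
where $\mathbf D$ and $\mathbf D'$ are deterministic non-negative diagonal matrices with trace at most one.

\begin{lemma}\label{lem:match}
Let $M$ be the maximum of at most $n^{10}$ observables. For all $s>0$ and every fixed $D>0$,
$$
\Pb(M(\W)\ge e^2s)\le(1+n^{-c})\Pb(M(\Y)\ge s)+n^{-D}.
$$
The same holds with $\W$ and $\Y$ interchanged.
\end{lemma}

\begin{lemma}\label{lem:upper}
W.o.p.\ the matrix $\Y$ satisfies~\eqref{eq:res} for all $u\in J$ and $n^{-1}\log n\le v\le1$.
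\end{lemma}

\begin{lemma}\label{lem:lower}
There is $c_1>0$ such that the expected number of eigenvectors of $\Y$ with $\lambda_k\in J$ and $n\|\uu_k\|_\infty^2<c_1L_n$ is $o(n)$.
\end{lemma}

\begin{lemma}\label{lem:pairs}
Fix $a\in(0,1)$ and let $N_x$ be the number of eigenvalues of $\Y$ in $I_x:=[x,x+a/n]$. Then $\E N_x(N_x-1)\le Ca^2+o(1)$ uniformly in $x\in J$, where $C$ does not depend on $a$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:res} and Theorem~\ref{th:main}$(i)$]
Let $z$ run over a grid of mesh $n^{-2}$ in the given region. Apply Lemma~\ref{lem:match} to the observables $1+\im\RR_{jj}(z)$, and separately to the observables $1+\im m_n(z)$. Lemma~\ref{lem:upper} then gives~\eqref{eq:res} for $\W$ on the grid, and Harnack's inequality extends it to all $z$. Now use~\eqref{eq:vec} with $v=n^{-1}\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}$(ii)$]
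Fix $a\in(0,1)$ and put $v:=(n\log^2n)^{-1}$, $v':=(n\log n)^{-1}$. With $p_k:=v^2/((\lambda_k-u)^2+v^2)$, consider the observables
$$
Q_{j,u}:=\frac{1+nv\im\RR_{jj}(u+iv)}{1+nv\im m_n(u+iv)}=\frac{1+\sum_kp_k\,n|\uu_k(j)|^2}{1+\sum_kp_k}.
$$
For $x\in J$ let $M_x$ be the maximum of $Q_{j,u}$ over all $j$ and all $u\in v\mathbb Z$ with $[u-v',u+v']\subset I_x$. For such $u$ and $\lambda_k\notin I_x$,
$$
p_k\le\frac2{\log^2n}\cdot\frac{n^{-2}}{(\lambda_k-u)^2+n^{-2}} .
$$
By~\eqref{eq:res} and~\eqref{eq:descent}, w.o.p.\ $\im m_n(u+i/n)\le C\log n$ and $\im\RR_{jj}(u+i/n)\le CL_n$, both for $\W$ and for $\Y$. Hence the eigenvalues outside $I_x$ contribute $o(L_n)$ to the numerator of $Q_{j,u}$ and $o(1)$ to its denominator. Also, every $I_x$ contains $O(\log n)$ eigenvalues.

Consider $\Y$ first. Suppose that $N_x=1$, that the eigenvalue $\lambda_k\in I_x$ is at distance at least $2v'$ from the endpoints of $I_x$, and that $n\|\uu_k\|^2_\infty\ge c_1L_n$. Taking $u$ within $v$ of $\lambda_k$, we get $M_x\ge c_1L_n/6$. So w.o.p.\ the indicator of $\{M_x\ge c_1L_n/6\}$ is at least the number of $\lambda_k\in I_x$ with the last two properties, minus $N_x(N_x-1)$. We integrate over $x$ and use~\eqref{eq:count} and Lemmas~\ref{lem:lower} and~\ref{lem:pairs}:
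\begin{equation}\label{eq:intY}
\int_J\Pb\big(M_x(\Y)\ge c_1L_n/6\big)\,dx\ge a\int_J\rho-Ca^2-o(1).
\end{equation}

Now consider $\W$. Put $c_2:=c_1/(12e^2)$, and let $\mathcal N$ be the number of $k$ with $\lambda_k\in J$ and $n\|\uu_k\|_\infty^2\ge c_2L_n$. If all eigenvectors with eigenvalue in $I_x$ have $n\|\uu_k\|_\infty^2<c_2L_n$, then the numerator of $Q_{j,u}$ is at most $o(L_n)+c_2L_n\sum_kp_k$, so $M_x<2c_2L_n$. Each eigenvalue belongs to $I_x$ for a set of $x$ of measure $a/n$. Therefore
\begin{equation}\label{eq:intW}
\int_J\Pb\big(M_x(\W)\ge2c_2L_n\big)\,dx\le\frac an\E\mathcal N+o(1).
\end{equation}
By Lemma~\ref{lem:match}, the integral in~\eqref{eq:intY} exceeds the one in~\eqref{eq:intW} by at most $o(1)$. Hence $\liminf n^{-1}\E\mathcal N\ge\int_J\rho-Ca$. Since $c_2$ does not depend on $a$, we may let $a\to0$. Comparison with~\eqref{eq:count} proves $(ii)$ with $c=\sqrt{c_2}$.
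\end{proof}

\section{Bounds for diagonal entries of the resolvent at intermediate scales}\label{sec:local}

In this section we assume $\mathbf{(C1)}$ and prove Lemma~\ref{lem:local}. Let $\mathcal F$ be the class of functions from the Riemann sphere to $[0,1]$ that are $1$-Lipschitz for the chordal metric $|r-r'|(1+|r|^2)^{-1/2}(1+|r'|^2)^{-1/2}$. Fix a uniformly dense sequence $\phi_1,\phi_2,\dots$ in $\mathcal F$.

The chordal metric is smaller than the Euclidean one and is preserved by $r\mapsto-1/r$. So for $\phi\in\mathcal F$ both $\phi(r)$ and $\phi(-1/(z+r))$ are $1$-Lipschitz in the Euclidean sense. By Lemma~\ref{lem:stable} and Jensen's inequality,
\begin{equation}\label{eq:cont}
|T_z\nu(\phi)-T_{z'}\nu'(\phi)|\le|z-z'|+Cd_1(\nu,\nu')^\beta .
\end{equation}
For $\kappa>0$ let $\mathcal M_\kappa$ be the set of probability measures $\mu$ with
$$
\mu\{r:\im r\ge\kappa,\ |r|\le1/\kappa\}\ge\tfrac12,\qquad\int|r|\,d\mu\le1/\kappa .
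$$

\begin{lemma}\label{lem:stein}
There is $c_0=c_0(\alpha,\delta)>0$ with the following property. Fix $K>0$. Uniformly in $z\in\mathbb D(J)$ and $\phi\in\mathcal F$, w.o.p.\ either $\int|r|\,d\mu_z>K$ or
\begin{equation}\label{eq:approx}
|\mu_z(\phi)-T_z\mu_z(\phi)|\le n^{-c_0}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:ball}
Fix $\kappa>0$. Uniformly in $z\in\mathbb D(J)$, w.o.p.\ either $\mu_z\notin\mathcal M_\kappa$ or $\im(-1/\RR_{jj}(z))\ge ct$ for all $j$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
By Proposition~\ref{prop:D}, the family $\{\nu_z:u\in J,\ 0\le v\le1\}$ is $d_1$-compact and its members are carried by $\C^+$. Hence some $d_1$-neighbourhood of it lies in $\mathcal M_\kappa$ for some $\kappa\in(0,1)$.

Take a product grid of mesh $n^{-4}$ in $\mathbb D(J)$. At all its points apply Lemma~\ref{lem:ball} with $\kappa/2$, and Lemma~\ref{lem:stein} with $K=2/\kappa$. As test functions we use $\phi_1,\dots,\phi_n$ and $\min(|r|,L_n)^2$; the last one belongs to $\mathcal F$ after division by a power of $\log n$. On the resulting event the argument is deterministic.

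Let $z$ be a grid point with $v\ge1/2$ or $\mu_z\in\mathcal M_{\kappa/2}$. Then~\eqref{eq:approx} holds, and we claim that $\int|r|^2d\mu_z\le C$. This is clear if $v\ge1/2$. Otherwise $y(\mu_z)\ge c$ and $\max_j|\RR_{jj}|\le C/t\le L_n$. By~\eqref{eq:approx} and Lemma~\ref{lem:stable},
$$
\int|r|^2d\mu_z\le\E(\im S)^{-2}+o(1)=y(\mu_z)^{-2/\beta}\E\Xi^{-2}+o(1)\le C .
$$
It follows that $d_1(\mu_z,\nu_z)\le\omega_n$ for a deterministic sequence $\omega_n\to0$. Indeed, a sequence of counterexamples would have a subsequence along which $z$ converges, contradicting Lemma~\ref{lem:compact} and the continuity of $\nu_z$. In particular, $\mu_z\in\mathcal M_\kappa$.

By~\eqref{eq:descent}, $\mu_{u+iv}\in\mathcal M_\kappa$ implies $\mu_{u+iv'}\in\mathcal M_{\kappa/2}$ for all $v'\in[v/2,v]$. Descending in $v$, we conclude that the previous paragraph applies at every grid point. Lemma~\ref{lem:ball} then gives the second assertion on the grid. The bound $|\partial_z\RR_{jj}|\le n^2$ and Harnack's inequality for $\im(-1/\RR_{jj})$ extend both assertions to $\mathbb D(J)$.
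\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stein}]
Put $\chi:=(1-(\int|r|\,d\mu_z-K)_+)_+$ and $\Phi:=\chi\cdot(\mu_z(\phi)-T_z\mu_z(\phi))$. A prime marks the same quantities built from $\RR':=\RR^{(1)}$. They do not depend on the first row. By~\eqref{eq:minor} we have $d_1(\mu_z,\mu_z')\le n^{-\varepsilon}$, so~\eqref{eq:cont} gives
\begin{equation}\label{eq:primes}
|\chi-\chi'|+|T_z\mu_z(\phi)-T_z\mu'_z(\phi)|+|\Phi-\Phi'|\le n^{-c}.
\end{equation}
Here and in the rest of this proof, $c$ depends only on $\alpha$ and $\delta$. Let $\E_1$ be the expectation over the first row $(x_1,\dots,x_n)$. We claim that
\begin{equation}\label{eq:bias}
\chi'\,|\E_1\phi(\RR_{11})-T_z\mu'_z(\phi)|\le n^{-c}.
\end{equation}

We may assume that $\int|r|\,d\mu_z'\le K+1$. By~\eqref{eq:schur},
$$
-\frac1{\RR_{11}}=z-x_1+\sum_{k\ne l}x_kx_l\RR'_{kl}+\sum_kx_k^2\RR'_{kk}.
$$
We have $\E\min(1,|x_1|)\le Cn^{-1/2}$. Let $M=n^{c'}$ with a small $c'>0$. With probability $1-O(M^{-\alpha})$ all $|x_k|$ are at most $M$. The truncated variables are centred, so by~\eqref{eq:C1} and~\eqref{eq:ward} the off-diagonal sum formed from them has second moment at most $CM^4/(nv)$. Hence, at the cost of $n^{-c}$, we may keep only $z$ and the diagonal sum.

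We now replace the $x_k^2$, one at a time, by independent copies $\sigma_k$ of $n^{-1/\beta}\Xi$. As a function of the $k$-th weight, the quantity under the expectation takes values in $[0,1]$ and is $|\RR'_{kk}|$-Lipschitz. Truncating at $M$ and integrating by parts, we bound the $k$-th error by
$$
|\RR'_{kk}|\int_0^M\big|\Pb(x_k^2>s)-\Pb(\sigma_k>s)\big|\,ds+\frac{CM^{-\beta}}n .
$$
By Lemma~\ref{lem:stable}, $\sigma_k$ obeys the same relations~\eqref{eq:C1} as $x_k^2$. So the integral is at most $Cn^{-1}(n^{-(1-\beta)/2}+Mn^{-\delta'})$, and the total error is at most $n^{-c}$. Finally, $\sum_k\sigma_k\RR'_{kk}$ has the law of $S$ with marks drawn from $\mu_z'$, as is seen by splitting the Poisson process according to the index $k$. This proves~\eqref{eq:bias}.

Let $p$ be a fixed even integer. By exchangeability of the rows,
$$
\E\Phi^p=\E\big[\chi\cdot(\phi(\RR_{11})-T_z\mu_z(\phi))\,\Phi^{p-1}\big].
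$$
Replace $\chi$, $\mu_z$ and $\Phi$ on the right by their primed versions, and then apply $\E_1$. By~\eqref{eq:primes} and~\eqref{eq:bias},
$$
\E\Phi^p\le C_pn^{-c}\,\E(|\Phi|+n^{-c})^{p-2}.
$$
Thus $\E^{1/p}\Phi^p\le C_pn^{-c/2}$. Markov's inequality with large $p$ gives the lemma with $c_0=c/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ball}]
Fix $j$, let $x$ be the $j$-th row, and put $\mathbf A:=\im\RR^{(j)}$. Then $0\le\mathbf A\le v^{-1}\mathbf I$ and $\im(-1/\RR_{jj})\ge x^{\mathsf T}\mathbf Ax$. If $\mu_z\in\mathcal M_\kappa$, then by~\eqref{eq:minor} at least $n/4$ diagonal entries of $\mathbf A$ lie in $[\kappa/2,2/\kappa]$. We condition on a minor with this property.

As in~\cite{BG1},~\cite{ALY}, we linearize by means of a centred Gaussian vector $g$ with covariance $\mathbf A$. If $\varphi$ is the characteristic function of an off-diagonal entry $h$, then
$$
\E e^{-\theta x^{\mathsf T}\mathbf Ax}=\E\prod_k\varphi(\sqrt{2\theta}\,g_k).
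$$
Take $\theta:=(C_1\log n)^{1/\beta}$. For $\sqrt{2\theta}\le|s|\le3\sqrt{2\theta}$, condition~\eqref{eq:C1} gives $\varphi(s)\ge0$ and
$$
1-\varphi(s)\ge c\Pb(1/2<|sh|\le1)\ge c\theta^\beta/n .
$$
The variable $n^{-1}\sum_k(1-||g_k|-2|)_+$ has mean at least $c$, and it is an $(nv)^{-1/2}$-Lipschitz function of a standard Gaussian vector. Hence, outside an event of probability $e^{-cnv}$, at least $cn$ of the $|g_k|$ lie in $[1,3]$. We obtain
$$
\Pb\big(x^{\mathsf T}\mathbf Ax\le\theta^{-1}\log n\big)\le n\big(e^{-c\theta^\beta}+e^{-cnv}\big)\le n^{1-cC_1}+ne^{-cn^\varepsilon}.
$$
Since $\theta^{-1}\log n=C_1^{-1/\beta}t$, it remains to choose $C_1$ large and to sum over $j$.
\end{proof}

\section{Moment matching}\label{sec:match}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Let $Q_i$ be the given observables and $p:=(D+11)\log n$. Put
$$
Z:=\sum_i\Big(\frac{Q_i}{es}\Big)^p,\qquad F:=\frac Z{1+Z}.
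$$
Then $F\ge1-n^{-D-1}$ if $M\ge e^2s$, and $F\le n^{-D-1}$ if $M<s$. Such smoothed maxima are standard, see e.g.~\cite{LLM}.

We interpolate between the two laws as in~\cite{KY}. Let $\W^\theta$, $0\le\theta\le1$, be obtained by taking each entry independently from $\W$ with probability $\theta$ and from $\Y$ otherwise. These matrices satisfy $\mathbf{(C1)}$ uniformly in $\theta$. By Gronwall's inequality it suffices to show that
\begin{equation}\label{eq:gronwall}
\Big|\frac d{d\theta}\E F(\W^\theta)\Big|\le n^{-c}\E F(\W^\theta)+n^{-D-1}.
\end{equation}

For a position $(j,k)$, $j\le k$, write
$$
x:=\psi_{jk}W_{jk},\qquad W_{jk}=x+d,\qquad Y_{jk}=x+\tilde d .
$$
Let $f$ be $F(\W^\theta)$ regarded as a function of this entry, the other entries being frozen. The derivative in~\eqref{eq:gronwall} is the sum over all positions of $\E[f(x+d)-f(x+\tilde d)]$.

Let $\Omega$ be the event on which the following three statements hold:
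\begin{itemize}
\item $|d|,|\tilde d|\le2n^{-1/2}$ at all positions;
\item $\sum_{j,k}\psi_{jk}\le Cn^{1+\beta}$;
\item all entries of the resolvent of $\W^\theta$ are bounded by $n^{2\varepsilon}$ at the spectral parameters of the $Q_i$.
\end{itemize}
It holds w.o.p. For the third statement, carry the bound~\eqref{eq:apriori} below $v_1$ by the descent inequality~\eqref{eq:descent}, and apply~\eqref{eq:dyadic}.

On $\Omega$, let the entry $(j,k)$ vary within $2n^{-1/2}$ of $x$. By the resolvent identity, the resolvent entries remain bounded by $\Gamma:=2n^{2\varepsilon}$. The derivatives of $\log Q_i$ of order $1\le l\le4$ are then at most $C\Gamma^{2l}$ in absolute value. So those of $Z$ are at most $C(p\Gamma^2)^lZ$, and
\begin{equation}\label{eq:self}
|f^{(l)}|\le C(p\Gamma^2)^lf\le n^{17\varepsilon}f .
\end{equation}
The case $l=1$ shows that $f$ varies by at most a factor $2$ in this range. In particular, $f(x)\le2F(\W^\theta)$ on $\Omega$. Everywhere we have $|f^{(l)}|\le n^C$, so the contribution of $\Omega^c$ to the estimates below is smaller than any power of $n^{-1}$.

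Expand $f$ at $x$ to the third order. Given $x$, the pair $(d,\tilde d)$ is independent of $f$, and $d$ and $\tilde d$ are symmetric. Thus the odd terms vanish. By the choice of $\varkappa$, their conditional second moments agree if $j\ne k$ and $\psi_{jk}=0$. In the other cases they differ by at most $2\tau/n$. By~\eqref{eq:mom}, their conditional fourth moments are at most $Cn^{-3+\beta}$. We use~\eqref{eq:self} for the second order term and for the remainder, and we sum over the positions. Up to a negligible error, the left-hand side of~\eqref{eq:gronwall} is at most
$$
Cn^{17\varepsilon}\Big(\frac\tau n\,(n^{1+\beta}+n)+n^2\cdot n^{-3+\beta}\Big)\E F(\W^\theta)\le Cn^{21\varepsilon-(1-\beta)}\E F(\W^\theta).
$$
Since $21\varepsilon<1-\beta$, this proves~\eqref{eq:gronwall}.
\end{proof}

\section{Bounds in the Gaussian divisible case}\label{sec:gauss}

\subsection{The upper bound}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
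We condition on a matrix $\B$ that satisfies~\eqref{eq:apriori} on $\mathbb D(J')$. Let $\G_s$ be a symmetric matrix Brownian motion with $\G_\tau=\sqrt\tau\G$. Let $\RR_s$ be the resolvent of $\B+\G_s$ and $m_s$ its normalized trace. Put $v_0:=An^{-1}\log n$, where $A$ is a large constant.

A {\it characteristic} is a solution $z_s$ of $\dot z_s=-m_s(z_s)$. We write $\eta_s:=\im z_s$. Along a characteristic, It\^o's formula gives
$$
d\RR_s(z_s)=-\RR_s\,d\G_s\,\RR_s+n^{-1}\RR_s^3\,ds .
$$
Put $h_j(s):=\im[\RR_s(z_s)]_{jj}$. By~\eqref{eq:ward}, both the drift and the rate of the quadratic variation of $\log h_j$ are bounded by $2/(n\eta_s^2)$.

Fix $z_0\in\mathbb D(J')$. Stop when $s=\tau$, or when $\eta_s=v_0/2$, or when $|\log(h_j(s)/h_j(0))|=1$ for some $j$. Up to this time $-\dot\eta_s=n^{-1}\sum_jh_j(s)\ge c$, and therefore
$$
\int\frac{ds}{n\eta_s^2}\le\frac C{nv_0}=\frac C{A\log n}.
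$$
By the exponential martingale inequality, the third way of stopping has probability at most $n^{1-cA}$. Choosing $A$ large, we exclude it for all $z_0$ in a grid of mesh $n^{-6}$.

For two characteristics the Cauchy--Schwarz inequality gives
$$
|m_s(z_s)-m_s(z_s')|\le-\tfrac12|z_s-z_s'|\,\frac d{ds}\log(\eta_s\eta_s').
$$
Hence $|z_s-z'_s|\le n|z_0-z_0'|$ as long as $\eta_s,\eta_s'\ge1/n$. By Harnack's inequality we conclude that, w.o.p., every characteristic with $z_0\in\mathbb D(J')$ and $\eta_\tau\ge v_0$ satisfies
\begin{equation}\label{eq:char}
c\,h_j(0)\le h_j(s)\le C\,h_j(0),\qquad 0\le s\le\tau,\quad 1\le j\le n .
\end{equation}

Now let $u\in J$ and $v_0\le v\le1/2$. Solve the equation backwards from $z_\tau=u+iv$. The starting point $z_0$ depends continuously on $v$. The bounds $|\dot\eta_s|\le1/\eta_s$ and $|m_s(z_s)|^2\le-\dot\eta_s/\eta_s$ give $\eta_0\le1$ and $|z_0-z_\tau|\le(\tau\log n)^{1/2}$. So $z_0\in\mathbb D(J')$ as soon as $\eta_0\ge v_1$, and this is the case for $v=1/2$. Whenever $\eta_0\ge v_1$, \eqref{eq:char} yields $\eta_0\ge c\tau>2v_1$. By continuity, $\eta_0\ge v_1$ for all $v\ge v_0$.

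Thus~\eqref{eq:char} and~\eqref{eq:apriori} give~\eqref{eq:res} for $v_0\le v\le1/2$. The remaining values of $v$ are covered by~\eqref{eq:descent}.
\end{proof}

\subsection{The lower bound}
We first show that there are many resonant rows. Let $\eta:=\Lambda v_1$, where the constant $\Lambda$ is chosen below. Let $\mathbf P=\mathbf P(u)$ be the spectral projection of $\Y$ associated with $[u-\eta,u+\eta]$.

\begin{lemma}\label{lem:resonant}
There are constants $\Lambda,c,C$ with the following property. For each $u\in J'$ with $|u|\ge t^{1/4}$, with probability at least $1-n^{-5}$,
\begin{equation}\label{eq:Omega}
\Tr\mathbf P\le Cn\eta,\qquad|\{j:\mathbf P_{jj}\ge c\eta/t\}|\ge n^{1-\varepsilon/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from $\im m_n(u+i\eta)\le C$. For the second, put $z:=u+iv_1$ and $\gamma:=\min(c_0,\varepsilon)/10$. By Lemma~\ref{lem:local} we may assume that $\int|r|\,d\mu_z\le C$, so that Lemma~\ref{lem:stein} applies.

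Let the marks $r_l$ have law $\mu_z$. We have $t^{-\beta/(1-\beta)}=\log n$. So by Lemma~\ref{lem:stable} there is a constant $M\ge1$ such that
\begin{equation}\label{eq:weak}
\Pb\Big(\sum_l\xi_l|r_l|\le Mt\Big)\ge n^{-\gamma}.
\end{equation}
Let $A:=\{r:|z+1/r|\le2Mt\}$. Apply~\eqref{eq:approx} to a multiple of a function that equals $1$ on $\{|z+1/r|\le Mt\}$, vanishes outside $A$, and has chordal Lipschitz constant $C/t$. This gives $\mu_z(A)\ge n^{-\gamma}/2$.

Let $r\in A$ and $s\in I:=[u^2,u^2+|u|t]$. Then $-1/r=u+e$ with $|e|\le3Mt\le|u|/2$, and
$$
|u+sr|=\frac{|u^2+ue-s|}{|u+e|}\le8Mt .
$$
The set $I\times A$ has $\Pi\otimes\mu_z$-measure between $ctn^{-\gamma}$ and $1$. The points $(\xi_l,r_l)$ outside this set are independent of those inside it. By~\eqref{eq:weak}, with probability at least $ctn^{-2\gamma}$ exactly one point lies in $I\times A$ and the others satisfy $\sum\xi_l|r_l|\le Mt$. In that case $|z+S|\le10Mt$. A second application of~\eqref{eq:approx} now gives
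$$
\mu_z\{r:|1/r|\le20Mt\}\ge n^{-3\gamma}\ge n^{-\varepsilon/2}.
$$

By Lemma~\ref{lem:local}, each $j$ with $|\RR_{jj}(z)|\ge(20Mt)^{-1}$ has $\im\RR_{jj}(z)\ge c/t$. On the other hand, splitting the spectral sum and using~\eqref{eq:apriori},
$$
\im\RR_{jj}(z)\le\frac{\mathbf P_{jj}}{v_1}+\frac2\Lambda\im\RR_{jj}(u+i\eta)\le\frac{\mathbf P_{jj}}{v_1}+\frac C{\Lambda t}.
$$
It remains to choose $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
{\it Step 1: a uniform vector in the range of $\mathbf P$.} Let $\mathbf P$ be any orthogonal projection satisfying~\eqref{eq:Omega}. Among the indices counted there, call $j$ and $l$ close if $\mathbf P_{jl}^2\ge\frac14\mathbf P_{jj}\mathbf P_{ll}$. Since $\sum_l\mathbf P_{jl}^2=\mathbf P_{jj}$, each index is close to at most $Ct/\eta\le Cn^{1-\varepsilon}$ indices. So we can select $cn^{\varepsilon/2}$ of them such that no two are close.

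Let $g$ be a standard Gaussian vector in the range of $\mathbf P$. For the selected indices, the variables $g(j)\mathbf P_{jj}^{-1/2}$ are standard Gaussian with correlations at most $1/2$. By Sudakov's minoration and Gaussian concentration, their maximum exceeds $c\sqrt{\log n}$ with probability $1-o(1)$. Also $\|g\|_2^2\le Cn\eta$ with probability $1-o(1)$. Hence a uniform unit vector $\uu$ in the range of $\mathbf P$ satisfies
\begin{equation}\label{eq:haar}
n\|\uu\|_\infty^2\ge c_1t^{-1}\log n=c_1L_n
\end{equation}
with probability $1-o(1)$, uniformly in $\mathbf P$.

{\it Step 2: an entropy estimate.} Condition on $\B$ and on the eigenvalues of $\Y$. The orthogonal matrix $\mathbf U=(\uu_1,\dots,\uu_n)$, with independent random signs of the columns, then has a density $q$ with respect to Haar measure, where
$$
\log q(\mathbf U)=\frac n{2\tau}\sum_k\lambda_k\,\uu_k^{\mathsf T}\B\uu_k+\mathrm{const}.
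$$
Let $b_k$ be the conditional expectation of $\uu_k^{\mathsf T}\B\uu_k$. We claim that $b_1\le\dots\le b_n$. Indeed, let $k>l$ and $\Delta:=\uu_k^{\mathsf T}\B\uu_k-\uu_l^{\mathsf T}\B\uu_l$, and let $\mathbf U'$ be $\mathbf U$ with these two columns exchanged. Then
$$
b_k-b_l=\frac12\int\Delta\,(q(\mathbf U)-q(\mathbf U'))\,d\mathbf U\ge0,
$$
because $\log(q(\mathbf U)/q(\mathbf U'))=\frac n{2\tau}(\lambda_k-\lambda_l)\Delta$.

Let $w=w(u):=\{k:|\lambda_k-u|\le\eta\}$. Let $\mathbf O$ be a Haar orthogonal matrix acting on the columns with indices in $w$. Then $\mathbf{UO}$ has density $\bar q(\mathbf U)=\E_{\mathbf O}q(\mathbf{UO})$. Denote by $\mathcal H(u)$ the relative entropy of $q$ with respect to $\bar q$, and by $\bar b$ the average of $b_k$ over $w$. Jensen's inequality $\log\bar q(\mathbf U)\ge\E_{\mathbf O}\log q(\mathbf{UO})$ gives
$$
\mathcal H(u)\le\frac n{2\tau}\sum_{k\in w}(\lambda_k-u)(b_k-\bar b)\le\frac{n\eta|w|}{2\tau}\,(b_{\max w}-b_{\min w}).
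$$
(If $w$ is empty, both sides are zero.)

Integrate the last bracket over $u\in J'$. Each non-negative increment $b_{k+1}-b_k$ is counted for a set of $u$ of measure at most $2\eta$. Moreover, $|b_k-\lambda_k|$ is at most the conditional expectation of $\sqrt\tau\|\G\|$. So the increments that occur have total expectation at most $|J'|+2\eta+2\sqrt\tau\E\|\G\|\le C$. Hence
\begin{equation}\label{eq:entropy}
\int_{J'}\E\big[\mathcal H(u);\,|w(u)|\le Cn\eta\big]\,du\le\frac{Cn^2\eta^3}\tau\le Cn^{-\varepsilon}.
\end{equation}

{\it Step 3: conclusion.} Let $N(u)$ be the number of $k\in w(u)$ for which $\uu_k$ violates~\eqref{eq:haar}. Let $f_u$ equal $N(u)/(Cn\eta)$ on the event~\eqref{eq:Omega} and zero elsewhere, so that $0\le f_u\le1$.

The rotation $\mathbf O$ preserves $\mathbf P$ and makes each $\uu_k$, $k\in w$, uniform in the range of $\mathbf P$. By Step 1, the mean of $f_u$ under $\bar q$ is $o(1)$. By Pinsker's inequality, its mean under $q$ is larger by at most $\sqrt{\mathcal H(u)}$. Together with~\eqref{eq:entropy} and Lemma~\ref{lem:resonant}, this gives
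$$
\int_{J'\cap\{|u|\ge t^{1/4}\}}\E N(u)\,du=o(n\eta).
$$
Each $k$ with $\lambda_k\in J$ and $|\lambda_k|\ge2t^{1/4}$ belongs to $w(u)$ for a subset of this domain of measure $2\eta$. By~\eqref{eq:apriori}, w.o.p.\ only $o(n)$ eigenvalues in $J$ have $|\lambda_k|<2t^{1/4}$. The lemma follows.
\end{proof}

\subsection{Close pairs of eigenvalues}
We use the following case of~\cite[Theorem~2.2]{LSY}. Let $\B$ be deterministic with $\|\B\|\le n^C$, and let $m_\B$ be the normalized trace of its resolvent. Suppose that
$$
c\le\im m_\B(u+iv)\le C\qquad\text{for }|u-x|\le G_0,\quad g_0\le v\le10 .
$$
Suppose also that, for some fixed $\epsilon>0$, we have $g_0\ge n^{-1+\epsilon}$, $G_0\le n^{-\epsilon}$ and $n^\epsilon g_0\le\tau\le n^{-\epsilon}G_0^2$. Let $\tilde\rho$ be the density at $x$ of the free convolution of the spectral measure of $\B$ with the semicircle law of variance $\tau$. Then for every $O\in C_c^\infty(\R^2)$ the eigenvalues of $\B+\sqrt\tau\G$ satisfy
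$$
\E\sum_{k\ne l}O\big(n\tilde\rho(\lambda_k-x),\,n\tilde\rho(\lambda_l-x)\big)\to\int O\rho_2 ,
$$
where $\rho_2$ is the limiting two-point function of the GOE in the bulk. This function is bounded.

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
Outside an event of probability $n^{-3}$, our matrix $\B$ satisfies these hypotheses for all $x\in J$, with $g_0=v_1$ and $G_0=n^{-1/10}$. This follows from~\eqref{eq:apriori} on $J'$, \eqref{eq:descent} and~\eqref{eq:C1}.

The Stieltjes transform of the free convolution solves $m=m_\B(z+\tau m)$ and satisfies $|m|\le\tau^{-1/2}$. If $z=x+iv$ with small $v$ and $\im m\ge1$, then $z+\tau m\in\mathbb D(J')$, and so $\im m\le C$. Thus $\tilde\rho\le C$. Now take $O$ with values in $[0,1]$, equal to $1$ on $[0,Ca]^2$ and supported in $[-Ca,2Ca]^2$. The convergence holds along every admissible sequence $(\B,x)$, so the resulting bound is uniform.
\end{proof}

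\section{The limiting equation}\label{sec:limit}

Here we prove Proposition~\ref{prop:D}. By Lemma~\ref{lem:stable}, a solution $\nu$ satisfies
\begin{equation}\label{eq:solmom}
\int|r|^q\,d\nu\le\E(\im S)^{-q}=y(\nu)^{-q/\beta}\E\Xi^{-q}<\infty,\qquad q>0 .
\end{equation}
The uniqueness argument compares two solutions in the hyperbolic geometry of $\C^+$, in the spirit of~\cite{FHS},~\cite{AB}. We combine this with a symmetry between the two ends of an edge.

\begin{proof}[Proof of Proposition~\ref{prop:D}$(i)$]
Let $v>0$. The map $T_z$ sends the probability measures on the compact set $\{r\in\overline{\C^+}:|r|\le1/v\}$ into themselves, and it is continuous by~\eqref{eq:cont}. The Schauder--Tychonoff theorem gives a fixed point, which is carried by $\C^+$.

Now let $\nu,\nu'$ be solutions at the same $z\in\overline{\C^+}$. Given a coupling of them, take i.i.d.\ pairs $(r_l,r_l')$ with that law, and set
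$$
r_0:=-\Big(z+\sum_l\xi_lr_l\Big)^{-1},\qquad r_0':=-\Big(z+\sum_l\xi_lr_l'\Big)^{-1}.
$$
This defines a continuous map of the compact convex set of couplings into itself. So we may assume that $(r_0,r_0')$ has the same law as $(r_l,r_l')$. Put $V:=|r-r'|$ and $U:=(\im r\,\im r')^{1/2}$. By a direct computation and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:rec}
r_0-r_0'=r_0r_0'\sum_l\xi_l(r_l-r'_l),\qquad U_0\ge|r_0r_0'|\sum_l\xi_lU_l,\qquad|r_0r_0'|\le\Big(\sum_l\xi_lU_l\Big)^{-2}.
\end{equation}

We first show that $\Theta:=\sum_l\xi_lV_l\big/\sum_l\xi_lU_l$ is integrable. By Lemma~\ref{lem:stable} and H\"older's inequality, it has all moments of order less than $\beta$. By~\eqref{eq:rec} we have $V_0/U_0\le\Theta$. For $\beta<q\le1$, subadditivity and~\eqref{eq:tilt} give
$$
\E\Theta^q\le\E\sum_l\Big(\frac{\xi_lU_l}{\sum_k\xi_kU_k}\Big)^q\Big(\frac{V_l}{U_l}\Big)^q=C_q\,\frac{\E\big[V^\beta(V/U)^{q-\beta}\big]}{\E U^\beta}.
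$$
By~\eqref{eq:solmom}, $V$ has all moments. So the right-hand side is finite whenever $\Theta$ has a finite moment of some order greater than $q-\beta$. After finitely many steps we reach $q=1$.

For non-negative functions $f,g$ of a pair, define the symmetric form
$$
\mathcal Q(f,g):=\E\int\frac{s\,f(r_1,r_1')\,g(r_2,r_2')}{|1-sr_1r_2|\,|1-sr_1'r_2'|}\,\Pi(ds).
$$
Let $(r_{0k},r'_{0k})$ be $(r_0,r_0')$ computed without the $k$-th point. Then $r_0=r_{0k}/(1-\xi_kr_kr_{0k})$, and likewise for $r_0'$. Mecke's formula gives
$$
\mathcal Q(f,g)=\E\Big[|r_0r_0'|\sum_k\xi_k\,g(r_k,r_k')\,\frac{f(r_{0k},r'_{0k})}{|r_{0k}r'_{0k}|}\Big].
$$
Applying~\eqref{eq:rec} to $(r_{0k},r'_{0k})$, we find
$$
\mathcal Q(V,U)\le\E\Big[|r_0r_0'|\sum_{k\ne l}\xi_k\xi_lU_kV_l\Big]\le\mathcal Q(U,V).
$$
The two ends are equal, and the middle term is at most $\E\Theta<\infty$. So the first inequality is an equality. This means that, almost surely,
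$$
\Big|\sum_{l\ne k}\xi_l(r_l-r_l')\Big|=\sum_{l\ne k}\xi_l|r_l-r'_l|\qquad\text{for all }k .
$$
Since the pairs are i.i.d., all non-zero values of $r-r'$ have one and the same deterministic argument. If $\Pb(V>0)>0$, the first identity in~\eqref{eq:rec} then forces $r_0r_0'>0$. This is impossible for two points of $\C^+$. Hence $r=r'$ and $\nu=\nu'$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $z_n\to z$ in $\overline{\C^+}$. Let $\mu_n$ be probability measures on $\overline{\C^+}$ with bounded second moments, such that $\mu_n(\phi_i)-T_{z_n}\mu_n(\phi_i)\to0$ for every $i$. If $\im z>0$ or $\liminf y(\mu_n)>0$, then a solution $\nu_z$ exists and $d_1(\mu_n,\nu_z)\to0$.
\end{lemma}

\begin{proof}
The sequence is $d_1$-precompact. By~\eqref{eq:cont}, every limit point $\mu$ satisfies $T_z\mu=\mu$. Under either hypothesis $\im(z+S)>0$ almost surely, so $\mu$ is a solution. It is unique by Proposition~\ref{prop:D}$(i)$.
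\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:D}$(ii)$]
Continuity on $\C^+$ follows from Lemma~\ref{lem:compact}. Let $u\in\D$. By~\eqref{eq:solmom} and the same lemma, $\nu_u$ exists, and every cluster value of $y(\nu_z)$ as $z\to u$ in $\C^+$ equals $0$ or $y(\nu_u)>0$. The second value occurs. If both occurred, then so would $y(\nu_u)/2$, because half-discs are connected. Hence $y(\nu_z)\to y(\nu_u)$.

It follows that all real $u'$ near $u$ lie in $\D$, and that $y(\nu_{u'})\ge y(\nu_u)/2$ for them. Lemma~\ref{lem:compact} now gives continuity at $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:D}$(iii)$]
Write $y:=y(\nu_z)$. For $z=iv$ the map $T_z$ preserves the measures on the imaginary axis, so $\nu_z$ is one of them. Hence $y=\E(v+y^{1/\beta}\Xi)^{-\beta}$. This rules out $y\to0$, and so $0\in\D$.

Let $\alpha\ge1$. By the symmetry $r\mapsto-\bar r$, it suffices to treat $u>0$. Suppose that $y\to0$ as $v\downarrow0$. From $\im r_0\ge|z+S|^{-2}\im S$ we get
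\begin{equation}\label{eq:one}
\E\big[|z+S|^{-\alpha}(y^{-1/\beta}\im S)^\beta\big]\le1 .
\end{equation}
Put $p_\pm:=\int(\re r)_\pm^\beta\,d\nu_z$. Then $\re S$ has the law of $p_+^{1/\beta}\Xi-p_-^{1/\beta}\Xi'$, where $\Xi'$ is an independent copy of $\Xi$. Its density is at most $C(\max p_\pm)^{-1/\beta}$. Therefore
$$
\max p_\pm\le\E|u+\re S|^{-\beta}\le C/\max p_\pm ,
$$
so the $p_\pm$ are bounded. Pass to a subsequence along which they converge. The limit of $p_-$ is positive. Otherwise $S$ would converge in law to a non-negative variable, $r_0$ would converge to a negative one, and Fatou's lemma would give a contradiction.

Split the Poisson process into two independent halves, so that $S=S'+S''$. The positive variable $\zeta:=y^{-1/\beta}\im S'$ has a law that does not depend on $v$. Along a further subsequence $(\zeta,S',S'')$ converges in law. In the limit, $S''$ is independent of $(\zeta,S')$, and both $S'$ and $S''$ are real, with a continuous density that is positive on $(-\infty,0)$. Thus $S'>-u$ with positive probability. Since $\alpha\ge1$, in the limit
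$$
\E\big[\zeta^\beta|u+S'+S''|^{-\alpha}\big]=\infty .
$$
By Fatou's lemma this contradicts~\eqref{eq:one}.
\end{proof}

\appendix
\section{Auxiliary lemmas}

\subsection{Inequalities for resolvent matrices}

\begin{lemma}
Let $\mathbf H$ be real symmetric, with resolvent $\RR$ and $j$-th row $x$. For $v>0$ and $s\ge1$,
\begin{gather}
|\RR_{jj}(u+iv/s)|\le s|\RR_{jj}(u+iv)|,\qquad \frac1s\le\frac{\im\RR_{jj}(u+iv/s)}{\im\RR_{jj}(u+iv)}\le s,\label{eq:descent}\\
\sum_k|\RR_{jk}|^2=v^{-1}\im\RR_{jj},\label{eq:ward}\\
-1/\RR_{jj}=z-H_{jj}+x^{\mathsf T}\RR^{(j)}x,\label{eq:schur}\\
\sum_k|\RR_{kk}-\RR^{(j)}_{kk}|\le1/v,\label{eq:minor}\\
\max_{k,l}|\RR_{kl}(z)|\le1+4\max_k\sum_{q\ge0:\,2^qv\le1}\im\RR_{kk}(u+i2^qv).\label{eq:dyadic}
\end{gather}
\end{lemma}

\begin{proof}
Identity~\eqref{eq:ward} follows from the spectral theorem. It implies $|\partial_v\RR_{jj}|\le v^{-1}\im\RR_{jj}$, which gives~\eqref{eq:descent}. Schur's formula gives~\eqref{eq:schur} and $\RR_{kk}-\RR^{(j)}_{kk}=\RR_{kj}^2/\RR_{jj}$, so~\eqref{eq:minor} follows from~\eqref{eq:ward}. For~\eqref{eq:dyadic}, the Cauchy--Schwarz inequality bounds the left-hand side by $\max_k\sum_l|\uu_l(k)|^2/|\lambda_l-z|$. If $2^qv\le|\lambda-z|<2^{q+1}v$, then $|\lambda-z|^{-1}\le4\im(\lambda-u-i2^qv)^{-1}$. Eigenvalues with $|\lambda-z|>1$ contribute at most $1$.
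\end{proof}

\subsection{Sums over the Poisson process}

\begin{lemma}\label{lem:stable}
$(i)$ The variable $\Xi$ has a bounded continuous density, positive on $(0,\infty)$, and finite moments of all real orders less than $\beta$. Moreover, $\Pb(\Xi>x)=x^{-\beta}(1+O(x^{-\beta}))$ as $x\to\infty$, and for all $x>0$
$$
\E\min(\Xi,x)\le Cx^{1-\beta},\qquad\Pb(\Xi\le x)\ge\tfrac12\exp\big(-Cx^{-\beta/(1-\beta)}\big).
$$
$(ii)$ Let $(U_l,F_l)$ be i.i.d.\ pairs of non-negative variables, independent of $\{\xi_l\}$, with $\E U^\beta<\infty$. Then $\sum_l\xi_lU_l$ has the law of $(\E U^\beta)^{1/\beta}\Xi$. If $\E U^\beta>0$ and $q>\beta$, then
\begin{equation}\label{eq:tilt}
\E\sum_l\Big(\frac{\xi_lU_l}{\sum_k\xi_kU_k}\Big)^qF_l=C_q\,\frac{\E[U^\beta F]}{\E U^\beta},\qquad C_q<\infty .
\end{equation}
\end{lemma}

\begin{proof}
The variable $\Xi$ is one-sided $\beta$-stable, and all statements in $(i)$ except the last one are classical, see~\cite{Zol}. For the last one, note that with probability $\exp(-s^{-\beta})$ no point exceeds $s$. The points below $s$ are independent of this event, and their sum has mean $\beta s^{1-\beta}/(1-\beta)$. Choose $s$ so that this mean equals $x/2$, and apply Markov's inequality.

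For $(ii)$ we may assume that $\E U^\beta>0$. By the mapping theorem, the points $\xi_lU_l(\E U^\beta)^{-1/\beta}$ with $U_l>0$ form a Poisson process of intensity $\Pi$. Their marks $F_l$ are i.i.d., independent of the points, and have the law of $F$ biased by $U^\beta$. This gives both claims. By Mecke's formula,
$$
C_q=\E\int\Big(\frac s{s+\Xi}\Big)^q\,\Pi(ds),
$$
which is a finite multiple of $\E\Xi^{-\beta}$.
\end{proof}

\end{document}
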